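\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\C{\mathbb C}\def\E{\mathbb E}\def\F{\mathbb F}\def\P{\mathbb P}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\L{\mathbb L}
\def\A{\mathcal A}\def\B{\mathcal B}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\O{\mathcal O}\def\V{\mathcal V}\def\X{\mathcal X}\def\cZ{\mathcal Z}
\def\ft{\mathfrak t}\def\ff{\mathfrak f}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\la{\lambda}
\def\si{\sigma}\def\ep{\epsilon}\def\om{\omega}\def\Om{\Omega}
\def\ov{\overline}\def\lra{\longrightarrow}
\def\lr#1{\langle #1\rangle}
\def\Mb{\overline{\mathcal M}_{1,1}}
\def\tr{\operatorname{tr}}\def\Vol{\operatorname{Vol}}
\def\Spec{\operatorname{Spec}}\def\vir{\mathrm{vir}}

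\begin{document}

\title{Genus-One Invariants of Nef Complete Intersections\\ in Toric Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The genus-one hyperplane property fails for complete intersections of divisors that are nef but not ample. We find its exact replacement in every projective toric manifold: the genus-one quasimap invariants of the complete intersection are an alternating sum of invariants of toric manifolds, weighted by lattice volumes. We deduce a genus-one mirror formula for all Calabi-Yau complete intersections of nef divisors, in any dimension and with any number of K\"ahler parameters. By reduction modulo a prime, we show that its holomorphic ambiguity is a sum of logarithms of discriminants.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Y\subset X$ be the zero locus of a section of a sum $V=L_1\oplus\dots\oplus L_r$ of globally generated line bundles. The genus-zero Gromov-Witten invariants of $Y$ are integrals of an Euler class over spaces of maps to $X$. For toric $X$, this hyperplane property leads to the mirror theorem of \cite{Gi1}. In genus one, it is obstructed by the groups $H^1(C,u^*V)$, which can be nonzero for two reasons.

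The first is that $u$ may contract the genus-one part of $C$. This is dealt with in \cite{LZ} and \cite{VZ}, with the help of the intersection numbers of \cite{Z1}. The outcome is the proof in \cite{Z2} and \cite{Po} of the prediction of \cite{BCOV} for complete intersections in $\P^n$. Unpointed quasimaps avoid such components altogether. They give another proof \cite{KL}, and apply to some two-parameter hypersurfaces \cite{Lho} and to Fano complete intersections in $\P^n$ \cite{GZZ}.

The second reason is that some $L_j$ may be trivial on a curve of nonzero degree. Passing to quasimaps does not remove this problem. It appears whenever some $L_j$ is not ample, for example for each complete intersection in a product of projective spaces whose degree matrix has a zero entry. Genus-one mirror formulas for multi-parameter complete intersections are predicted in \cite{HKTY}, and the expectation that the genus-one invariants of toric complete intersections come from equivariant genus-zero data is stated in \cite{Gi2}. The theory of \cite{CJR} records the failure of the hyperplane property in additional invariants. In this paper we compute this failure, in genus one, for all toric $X$.

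From now on, $X$ is a smooth projective complex toric variety, the $L_j$ are nef, and $Y$ is the zero locus of a general section $s$ of $V$, of dimension $n\ge1$. We assume that $s$ is a regular sequence in the Cox ring. This is automatic if $c_1(X)-c_1(V)$ is nef; see Subsection~\ref{qm_subs}. For $\be\in H_2(X;\Z)-0$, let $Q(X,\be)$ be the moduli space of unpointed genus-one $(0+)$-stable quasimaps of \cite{CKM}. Let $Q(Y,\be)$ be the union of the corresponding spaces for $Y$ over the classes with image $\be$. We denote the Hodge line bundle by $\E$ and put $\la=c_1(\E)$.

The total space $\X$ of $V^*$ is toric. Let $T$ be its torus, $M$ the character lattice, $\ft=\operatorname{Hom}(M,\Q)$, and $R\in\ft$ the cocharacter that scales the fibers. The monomials which are regular on $\X$ span a cone $K$, the Cayley cone of the polytopes of the $L_j$. For each face $\tau$ of $K$, we put
$$\ft_\tau=\tau^\perp\subset\ft,\qquad \ep_\tau=(-1)^{\dim\tau}\Vol(\tau).$$
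Here $\Vol(\tau)$ is the normalized volume of the lattice polytope $\tau\cap\{R=1\}$, and $\Vol(0)=1$. The cones of the fan of $\X$ that lie in $\tau^\perp$ define a toric manifold $\X_\tau$, which we call a \emph{slice}; in particular, $\X_0=\X$. If $\ga$ is a Chow cohomology class on $Q(X,\be)$, equivariant for the torus of $X$, let
$$\lr{\ga}_{\tau,\be}=\int_{[Q(\X_\tau,\be)]^\vir}\ga .$$
This integral is defined by localization and is a rational function on $\ft_\tau$. It is zero if $\be\notin H_2(\X_\tau)$.

Choose a complete flag $\ff_0\subset\ff_1\subset\ldots$ in $\ft$ such that $\ft=\ft_\tau\oplus\ff_{\dim\tau}$ for every $\tau$. Let $R_\tau\in\ft_\tau$ be the first component of $R$ in this decomposition. If $\ft_\tau\ne0$, let $t_\tau$ be a generator of the line $\ft_\tau\cap\ff_{\dim\tau+1}$; otherwise, put $t_\tau=0$.

\begin{thm}\label{main_thm}
If $\be\neq0$ and the degree of $\ga$ is the virtual dimension of $Q(Y,\be)$, then
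$$\int_{[Q(Y,\be)]^\vir}\ga=(-1)^{c_1(V)\cdot\be}\sum_\tau\ep_\tau
\Big(\lr{\ga}_{\tau,\be}(t_\tau)+\lr{\la\ga}_{\tau,\be}(R_\tau)\Big).$$
\end{thm}

\begin{crl}\label{main_crl}
If in addition $R\in\ff_1$ and $v=c_1(V)\cdot\be$, then
$$\int_{[Q(Y,\be)]^\vir}\ga=\int_{[Q(X,\be)]^\vir}\ga\,c_v(R\pi_*u^*V)
+(-1)^v\sum_{\tau\ne0}\ep_\tau\lr{\ga}_{\tau,\be}(t_\tau),$$
where $\pi$ and $u$ are the universal curve and the universal quasimap.
\end{crl}

Indeed, in this case $R_\tau=0$ for $\tau\ne0$, and we can take $t_0=R_0=R$. By Serre duality, localization for the scaling action with weight $w$ inserts
$(-1)^v\sum_i(\la-w)^{v-i}c_i(R\pi_*u^*V)$. Since $\la^2=0$, the two terms with $\tau=0$ add up to the first integral on the right.

This integral is the answer that the hyperplane property would give. For an example of its failure, take $X=\P^2\times\P^1$, $V=\O(3,0)\oplus\O(0,2)$, and $\be=(d,0)$. Then $Y$ consists of two plane cubics. The first integral exceeds the invariant of $Y$ by $27^d/12d$. Three faces $\tau\ne0$, with $\ep_\tau=-1,-1,2$, cancel the excess. Some hypothesis on $X$ is needed for such a statement: a product of two elliptic curves has no nonzero invariants of positive degree, while its fibers do.

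Suppose now that $c_1(V)=c_1(X)$. Let $D_i$ be the toric divisors of $X$, $\{H_a\}$ a basis of $H^2(X;\Z)$, and $q^\be=\prod q_a^{H_a\cdot\be}$. We define $I_0$ and $I_1$ by the sum over effective classes
$$\sum_\be q^\be\prod_j\prod_{c=1}^{L_j\cdot\be}(L_j+cz)
\prod_i\frac{\prod_{c\le0}(D_i+cz)}{\prod_{c\le D_i\cdot\be}(D_i+cz)}
=I_0+\frac{I_1}z+\ldots$$
The mirror map and the genus-one Gromov-Witten potential of $Y$ are
$$\mathbf T=\sum_aH_a\log q_a+\frac{I_1}{I_0},\qquad
F_1^Y=-\frac1{24}\int_Y\mathbf T\,c_{n-1}(Y)+\sum_{\be\ne0}\mathrm{GW}_{1,\be}(Y)\,e^{\mathbf T\cdot\be}.$$
Each slice is now a toric Calabi-Yau manifold. In Subsection~\ref{mirror_subs} we attach to it series $b_{\tau,k}$, obtained from its hypergeometric series by Gaussian elimination, and two explicit rational one-forms $\om_\tau(t)$ and $\om^\la_\tau(t)$, depending on $t\in\ft_\tau$. They are written in the variables $y^\be=(-1)^{c_1(V)\cdot\be}q^\be$. Let $\Delta_1,\ldots,\Delta_m$ be the irreducible non-monomial factors of the principal $A$-determinant \cite{GKZ} of the rays of $\X$, in the same variables.

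\begin{thm}\label{mirror_thm}
If $c_1(V)=c_1(X)$, there are rational numbers $c_l$ and $c'_a$ such that, up to a constant,
$$F_1^Y=\frac{\chi(Y)}{24}\log I_0+\frac12\sum_{\tau,k}\ep_\tau\,k\log b_{\tau,k}
+\sum_{l=1}^mc_l\log\Delta_l+\sum_ac_a'\log q_a.$$
The number $c_l$ is the residue along $\{\Delta_l=0\}$ of the form
$\sum_\tau\ep_\tau\big(\om_\tau(t_\tau)+\om^\la_\tau(R_\tau)\big)$.
\end{thm}

The numbers $c_a'$ are fixed by the classical term of $F_1^Y$. Thus, Theorem~\ref{mirror_thm} determines $\mathrm{GW}_{1,\be}(Y)$ for every $\be\in H_2(X;\Z)$. It covers every Calabi-Yau complete intersection in a product of projective spaces. The formula has the shape predicted in \cite{BCOV}: the $b_{\tau,k}$ are determinants of periods, and the last two sums are the holomorphic ambiguity. We obtain the $c_l$ as residues, not by a combinatorial rule, and we do not compare the formula with the analytic torsion of a compact mirror.

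Theorem~\ref{main_thm} is a genus-one counterpart of Kouchnirenko's formula \cite{Ko}, and the weights $\ep_\tau$ are those in the formula of \cite{BB} for the Euler characteristic. Its proof uses the $p$-fields of \cite{CL} and the cosections of \cite{KiL}. The vector fields of $T$ give a map from $\ft\otimes\E^*$ to the obstruction bundle. Pulling back the virtual normal cone by this map, we obtain an equivariant cycle which behaves like a characteristic cycle for the orbit stratification. It computes the invariants of the slices and also those of $Y$, even though $T$ does not act on $Y$.

Theorem~\ref{mirror_thm} then follows from Givental's formula \cite{Gi2} for the slices, once the forms $\om_\tau$ are known to have simple poles. Many critical points of the mirror can escape to infinity along a component of the discriminant. We avoid analyzing them by passing to characteristic $p$, where the $p$-curvature splits the hypergeometric system into systems of rank one. The spectrum of the $p$-curvature that we use is of the kind studied in \cite{EV}, and the forms $\om_\tau$ are analogous to those of \cite{JMU}.

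\section{Preliminaries}

\subsection{Quasimaps and Slices}\label{qm_subs}

Chow groups are taken with rational coefficients. We first check the claim about regular sequences. Let $v_i$ be the rays of $X$ and $J$ a set of them. Expressing $\sum_{i\in J}v_i$ in a maximal cone that contains it gives a class $\be_J$ with $c_1(X)\cdot\be_J\le|J|$. If $L$ is nef, $L\cdot\be_J$ is the order along $\{x_i=0:i\in J\}$ of the monomial section of $L$ attached to this cone. Thus, if $c_1(X)-c_1(V)$ is nef, at most $|J|$ components of $s$ vanish identically on this subspace. The others cut its dense torus properly, by Bertini's theorem. This proves the claim.

The domain of an element of $Q(X,\be)$ is a smooth genus-one curve or a cycle of rational curves. Its dualizing sheaf is therefore the pullback of $\E$. On the smooth stack $\mathfrak M$ of such curves, a local choice of a marked point gives Weierstrass invariants in $\E^4$ and $\E^6$ with no common zero. They are independent of the choice, since this is so on the dense locus of smooth curves. We obtain a morphism
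$$\mathfrak M\lra\P(4,6)=\Mb$$
which respects $\E$. Recall that $\la^2=0$ and $\int_{\Mb}\la=1/24$.

Since the $L_j$ are nef, $\X$ is a GIT quotient $\C^A/\!\!/G$, where $A$ is its set of rays. It is projective over
$$\A=\Spec\C[K\cap M].$$
The space $Q(\X,\be)$ parametrizes quasimaps $u$ to $X$ with a section of $u^*V^*$. It is proper over $\A$ by \cite{CKM}. Let $O_\tau\subset\A$ be the orbit corresponding to $\tau$. Its dimension is $\dim\tau$, and its stabilizer $T_\tau$ is the torus of $\X_\tau$. A splitting $T=O_\tau\times T_\tau$ identifies the open set $\bigcup_{\si\supset\tau}O_\si$ with $O_\tau\times\A_\tau$, where $\A_\tau=\Spec H^0(\O_{\X_\tau})$. Over this set, the Cox coordinates of the rays outside $\tau^\perp$ are invertible. Thus, the preimage of this set in $Q(\X,\be)$ is
\begin{equation}\label{prod_e}
O_\tau\times Q(\X_\tau,\be).
\end{equation}

If $T$ acts on a space $S$ over $\Mb$, let $S^\E$ be its twist by the frame bundle of $\E$ through the cocharacter $R$. Equivariant classes on $S$ induce classes on $S^\E$, and
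\begin{equation}\label{twist_e}
m\in M\quad\hbox{induces}\quad m(R)\la .
\end{equation}
The space $Q(\X,\be)^\E$ parametrizes quasimaps to $X$ with a section of $u^*V^*\otimes\om_C$, i.e.~with $p$-fields. The section $s$ defines a function $W$ on $\A$ of $R$-degree one. Its differential induces a cosection $\kappa$ of the obstruction sheaf of $Q(\X,\be)^\E$, with values in $R^1\pi_*\om_\pi=\O$. By the main theorem of \cite{CJW}, applied to quasimaps, the corresponding localized virtual class is
\begin{equation}\label{pfield_e}
\big[Q(\X,\be)^\E\big]^\vir_\kappa=(-1)^{c_1(V)\cdot\be}\,[Q(Y,\be)]^\vir.
\end{equation}

\subsection{Outline of Proof of Theorem~\ref{main_thm}}

We write $\tau\lessdot\si$ if $\tau$ is a facet of $\si$. In this case, $\si$ defines a ray in the character lattice of $T_\tau$. Let $w_{\si\tau}$ be its primitive generator. It is a linear function on $\ft_\tau$ with kernel $\ft_\si$. The next statement is proved in Subsection~\ref{cycle_subs}.

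\begin{prp}\label{cycle_prp}
With $\be$ and $\ga$ as in Theorem~\ref{main_thm}, there are $a_\si\in\Q$ and $m_\si\in M\otimes\Q$, indexed by the faces of $K$, such that
\begin{gather}
24\lr{\la\ga}_{\tau,\be}=m_\tau,\qquad
24\lr{\ga}_{\tau,\be}=a_\tau-\sum_{\si\gtrdot\tau}\frac{m_\si}{w_{\si\tau}}
\qquad\hbox{on }\ft_\tau,\hbox{ for all }\tau,\label{slice_e}\\
24\int_{[Q(Y,\be)]^\vir}\ga=(-1)^{c_1(V)\cdot\be}\sum_\si\ep_\si\big(a_\si+m_\si(R)\big).\label{global_e}
\end{gather}
\end{prp}

We deduce Theorem~\ref{main_thm}. Fix $\si\ne0$. For $\tau\lessdot\si$, the vector $t_\tau$ lies in $\ff_{\dim\si}$, and so not in $\ft_\si$. Put
$$n_\tau=t_\tau/w_{\si\tau}(t_\tau)\in\ff_{\dim\si}.$$
On the span of $\si$, this is the primitive inner normal to $\tau$. A point $m$ of the polytope $\si\cap\{R=1\}$ divides it into pyramids of volumes $\Vol(\tau)m(n_\tau)$. Thus, $\sum_\tau\Vol(\tau)n_\tau$ equals $R$ modulo $\ft_\si$; this holds for $\dim\si=1$ as well. Since this sum lies in $\ff_{\dim\si}$,
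$$\sum_{\tau\lessdot\si}\ep_\tau n_\tau=-\ep_\si(R-R_\si).$$
For $\si=0$, both sides are zero. By \eqref{slice_e},
\begin{align*}
24\sum_\tau\ep_\tau\big(\lr{\ga}_{\tau,\be}(t_\tau)+\lr{\la\ga}_{\tau,\be}(R_\tau)\big)
&=\sum_\si\ep_\si\big(a_\si+m_\si(R-R_\si)+m_\si(R_\si)\big)\\
&=\sum_\si\ep_\si\big(a_\si+m_\si(R)\big).
\end{align*}
The theorem now follows from \eqref{global_e}.

\subsection{Mirror of a Slice}\label{mirror_subs}

Suppose that $c_1(V)=c_1(X)$ and $\cZ$ is a slice. In this subsection and in Subsections~\ref{trace_subs} and~\ref{log_subs}, we drop the subscript $\tau$. Let $v_\nu$ be the rays of $\cZ$, and put
$$\L=H_2(\cZ;\Z)=\Big\{(d_\nu):\sum_\nu d_\nu v_\nu=0\Big\},\qquad\B=\Spec\Q[\L].$$
We have $\sum d_\nu=0$ on $\L$. Choose a basis $d^{(i)}$ of $\L$, with coordinates $y_i$ on $\B$, and a linear lift $t\mapsto(t_\nu)$ with $\sum t_\nu v_\nu=t$. We put
$$\theta_i=y_i\frac{\partial}{\partial y_i},\qquad w_\nu(x)=t_\nu+\sum_id_\nu^{(i)}x_i.$$
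The equivariant toric divisors of $\cZ$ are $w_\nu(H)$ for unique classes $H_i$.

Let $\cM$ be the quotient of $\Q[\L][t,z]\lr{z\theta}$ by the left ideal generated by the operators
\begin{equation}\label{box_e}
\square_d=\prod_{d_\nu>0}\prod_{c=0}^{d_\nu-1}\big(w_\nu(z\theta)-cz\big)
-y^d\prod_{d_\nu<0}\prod_{c=0}^{-d_\nu-1}\big(w_\nu(z\theta)-cz\big),\qquad d\in\L.
\end{equation}
It is graded, with $t$, $z$, and $z\theta$ of degree one. These operators annihilate
$$I=y^{H/z}\sum_dy^d\prod_\nu\frac{\prod_{c\le0}(w_\nu(H)+cz)}{\prod_{c\le d_\nu}(w_\nu(H)+cz)}.$$
The ring $\cM/z\cM$ is defined by the equations
\begin{equation}\label{crit_e}
\prod_{d_\nu>0}w_\nu(x)^{d_\nu}=y^d\prod_{d_\nu<0}w_\nu(x)^{-d_\nu},\qquad d\in\L.
\end{equation}

Let $\B^\circ\subset\B$ be the complement of the zero set of the principal $A$-determinant, and $N=\dim H^*(\cZ)$. The module $\cM$ is locally free of rank $N$ over $\O_{\B^\circ}[t,z]$. We recall the standard argument; compare \cite{Ad}. For fixed $y$, \eqref{crit_e} defines the semigroup ring of the $v_\nu$. This ring is normal, since the fan is smooth with convex support, and hence Cohen-Macaulay. For $y\in\B^\circ$, the components of $t$ form a system of parameters, of multiplicity equal to the number $N$ of maximal cones. By graded Nakayama, $\cM$ is locally generated by $N$ homogeneous elements. They are independent, because $I$ provides $N$ independent solutions.

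A \emph{frame} is a homogeneous basis $e_1=1,e_2,\ldots,e_N$ of $\cM\otimes\Q(y)$ over $\Q(y)[t,z]$. We require that, for each $k$, the exterior product of its elements of degree $k$ generate the determinant of the degree-$k$ part of $\cM/(t,z)\cM$ over all of $\B^\circ$. Since $\operatorname{Pic}\B^\circ=0$, this can be arranged by rescaling. Let $\mu$ be the diagonal matrix of the degrees $\mu_a$ of the $e_a$. We define a matrix of rational one-forms by
$$\sum_i(z\theta_i\,e_a)\,d\log y_i=\sum_b\Om_{ab}e_b,\qquad\Om=\Om_0+z\Om_1+\ldots$$

Let $\phi_1=1,\ldots,\phi_N$ be homogeneous polynomials in $H$ that form a basis of $H^*(\cZ)$. By the toric mirror theorem \cite{Gi2,CCIT}, $I$ is the equivariant $J$-function of $\cZ$ evaluated along a mirror map. The derivatives $J_a=z\partial_{\phi_a}J$ along this map satisfy
$$J_1=I,\qquad J_a=y^{H/z}\big(\phi_a+O(1/z)\big),\qquad z\,dJ_a=\sum_b\mathsf A_{ab}J_b,$$
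where $\mathsf A$ is quantum multiplication by the differential of the mirror map. It is polynomial in $t$ and independent of $z$. Thus,
\begin{equation}\label{gauge_e}
e_aI=\sum_bB_{ab}J_b,\qquad z\,dB+B\mathsf A=\Om B,
\end{equation}
for a homogeneous matrix $B=B_0+zB_1+\ldots$ which is polynomial in $(t,z)$. Its inverse is also polynomial, since the corresponding matrix for the operators $\phi_a(z\theta)$ is the identity at $y=0$. We can therefore assume that $\deg\phi_a=\mu_a$. The diagonal block of $B$ in degree $k$ depends only on $y$. We denote its determinant by $b_k$. The expansion of $J_a$ above determines $B$ from $I$; this is the usual Birkhoff factorization.

For general $(y,t)$, the equations \eqref{crit_e} have $N$ distinct solutions $x_\al$. They are the critical points of the phase of
$$\int\exp\Big(\frac1z\sum_\nu(w_\nu-t_\nu\log w_\nu)\Big),$$
where the integral is taken in $\{w:w^d=y^d~\forall\, d\in\L\}$, against the invariant volume form. Up to a factor independent of $y$, its stationary phase expansion at $x_\al$ is
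$$\mathcal I_\al=e^{u_\al/z}h_\al^{-1/2}(1+r_\al z+\ldots).$$
Here $h_\al$ is the Hessian in logarithmic coordinates, and $h_\al,r_\al,\ldots$ are rational in $(x_\al,t)$. Since $\sum w_\nu(x)=\sum t_\nu$,
\begin{equation}\label{du_e}
du_\al=\sum_ix_{\al,i}\,d\log y_i=-\sum_\nu t_\nu\,d\log w_\nu(x_\al).
\end{equation}
The series $\mathcal I_\al$ is annihilated by \eqref{box_e}. With $U=\operatorname{diag}(u_\al)$, the matrix
$\Phi=(e^{-u_\al/z}e_a\mathcal I_\al)=\Phi_0+z\Phi_1+\ldots$
therefore satisfies
\begin{equation}\label{Phi_e}
z\,d\Phi+\Phi\,dU=\Om\Phi.
\end{equation}
Up to the factors $h_\al^{-1/2}$, the matrix $\Phi_0$ evaluates a basis of $\cM/z\cM$ at the $x_\al$, and so is invertible. We put
\begin{equation}\label{om_e}
\om(t)=\frac1{48}\sum_\al d\log h_\al+\frac12\tr(\Phi_0^{-1}\Phi_1\,dU)-\frac12\tr(\mu\Om_1),
\qquad\om^\la(t)=\frac1{24}\tr\Om_0.
\end{equation}
The first form is symmetric in the critical points, and hence rational in $(y,t)$. The second is linear in $t$ and equals $\frac1{24}\sum du_\al$.

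\subsection{Outline of Proof of Theorem~\ref{mirror_thm}}

We write $\equiv$ for equality of one-forms modulo constant combinations of the $d\log y_i$. The next two statements are proved in Subsections~\ref{trace_subs} and~\ref{log_subs}.

\begin{lmm}\label{trace_lmm}
For every slice and every frame,
$$d\sum_{\be\neq0}y^\be\lr{1}_{\be}\equiv\om+\frac12\sum_kk\,d\log b_k,\qquad
d\sum_{\be\ne0}y^\be\lr{\la}_{\be}\equiv\om^\la.$$
\end{lmm}

\begin{prp}\label{log_prp}
If $t\in\ft$ lies outside a proper Zariski closed subset, then $\om(t)$ and $\om^\la(t)$ have at most simple poles on the projective space with affine coordinates $y_i$.
\end{prp}

The unpointed genus-one wall-crossing formula, stated in \cite{CK} and proved in general in \cite{Zh}, reads
\begin{equation}\label{wall_e}
F_1^Y=\frac{\chi(Y)}{24}\log I_0-\frac1{24}\sum_a\log q_a\int_YH_ac_{n-1}(Y)
+\sum_{\be\ne0}q^\be\deg[Q(Y,\be)]^\vir.
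\end{equation}
Take a general rational flag. By \eqref{wall_e}, Theorem~\ref{main_thm}, and Lemma~\ref{trace_lmm},
\begin{equation}\label{total_e}
dF_1^Y-\frac{\chi(Y)}{24}d\log I_0-\frac12\sum_{\tau,k}\ep_\tau k\,d\log b_{\tau,k}
\equiv\om_Y:=\sum_\tau\ep_\tau\big(\om_\tau(t_\tau)+\om_\tau^\la(R_\tau)\big).
\end{equation}
Each summand of $\om_Y$ is closed by Lemma~\ref{trace_lmm}. It has simple poles by Proposition~\ref{log_prp} and the linearity of $\om^\la$. Such a form on a projective space is a constant combination of forms $d\log f$, with $f$ a polynomial. Thus, so is $\om_Y$.

It remains to locate the poles. By \eqref{total_e}, a change of the flag or of the frames changes $\om_Y$ only by a combination of the $d\log q_a$ and $d\log\Delta_l$. Fix a point $y$ of the torus at which no $\Delta_l$ vanishes. We can choose frames which are bases near $y$. For each $\tau$, the variety \eqref{crit_e} at $y$ is finite and generically \'etale over the $t$-space. We can therefore choose the flag so that its fiber over each $t_\tau$ consists of nondegenerate critical points with all $w_\nu\ne0$. Every term of \eqref{om_e} is then regular at $y$. It follows that
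$$\om_Y\equiv\sum_lc_l\,d\log\Delta_l.$$
The form $\om_Y$ is defined over $\Q$, as are the discriminants $\Delta_l$, which are absolutely irreducible. Thus, all the coefficients are rational. This concludes the proof of Theorem~\ref{mirror_thm}.

\emph{Remark:} For the quintic threefold, only $\tau=0$ contributes. Take the frame $(z\theta)^k$, and put $\Delta=1-5^5q$ and $\mathbf T=\mathsf TH$. By the identities of \cite{ZZ},
$$\frac12\sum_kk\log b_k=-2\log I_0-\frac12\log\theta\mathsf T-\frac72\log\Delta.$$
The three terms of $\om$ and the form $\om^\la(R)$ have residues $-\frac1{12}$, $-\frac{13}{24}$, $4$, and $\frac1{24}$ at $\Delta=0$. The total coefficient of $\log\Delta$ is thus $-\frac1{12}$, in agreement with \cite{BCOV} and \cite{Z2}.

\section{Proofs of Main Structural Results}

\subsection{Proof of Proposition~\ref{cycle_prp}}\label{cycle_subs}

Let $Q=Q(\X,\be)$, and let $\mathbb T$ be the tangent complex of $[\C^A/G]$. The obstruction theory of $Q$ over $\mathfrak M$ is dual to $R\pi_*u^*\mathbb T$. The action of $T$ gives a morphism
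$$\ft\otimes R\pi_*\O\lra R\pi_*u^*\mathbb T.$$
The complex $R\pi_*\O$ splits equivariantly as $\O\oplus\E^*[-1]$. A retraction onto $\O$ is given by the product with the Atiyah class of the polarization, followed by the trace and by division by the degree. Put $F=\ft\otimes\E^*$. For a suitable equivariant resolution $[E_0\to E_1]$ of $R\pi_*u^*\mathbb T$, the resulting morphism from $F[-1]$ is represented by a map of vector bundles
$$\iota\!:F\lra E_1.$$
Let $\mathbf C\subset E_1$ be the cone of \cite{BF}, so that $[Q]^\vir=0^![\mathbf C]$. Since $\iota$ is a local complete intersection morphism, we can define
$$\zeta=\iota^![\mathbf C]\in A^T_*\big(\iota^{-1}\mathbf C\big).$$

We first determine the support of $\zeta$. A monomial $\chi^m$, with $m\in K\cap M$, maps $Q$ to the space $\C\times\mathfrak M$ of maps to $\C$, compatibly with the obstruction theories. The latter space is smooth over $\mathfrak M$ and has obstruction bundle $\E^*$. Thus, $\mathbf C$ is contained in the kernel of the induced map $E_1\to\E^*$. The composition of this map with $\iota$ is
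\begin{equation}\label{comp_e}
\xi\otimes\eta\longmapsto m(\xi)\,\chi^m(u)\,\eta.
\end{equation}
If $u$ lies over $O_\si$, then $\chi^m(u)\ne0$ for all $m\in\si\cap M$. The fiber of $\iota^{-1}\mathbf C$ over $u$ is thus contained in $\ft_\si\otimes\E^*$. It follows that the proper map $Q\to\A\times\Mb$ sends $\iota^{-1}\mathbf C$ into
$$\Lambda=\bigcup_\si\Lambda_\si,\qquad\Lambda_\si=\ov O_\si\times(\ft_\si\otimes\E^*),$$
where the second factor is the total space of a bundle over $\Mb$. Each $\Lambda_\si$ has dimension $\dim T+1$.

The space $\Lambda$ is stratified by the sets $O_\si\times(\ft_\si\otimes\E^*)$. The equivariant Chow group of each is generated by its fundamental class over the ring generated by $M$ and $\la$. By excision, the classes $[\Lambda_\si]$ generate $A^T_*(\Lambda)$ over this ring. The class $\ga\cap\zeta$ has dimension $\dim T$. Its pushforward to $\Lambda$ can therefore be written as
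\begin{equation}\label{exp_e}
\sum_\si(a_\si\la+m_\si)\cap[\Lambda_\si],\qquad a_\si\in\Q,\quad m_\si\in M\otimes\Q.
\end{equation}
We fix one such expression.

We next verify \eqref{slice_e}. On the open set \eqref{prod_e}, the obstruction theory is a direct sum. The factor $O_\tau$ is smooth and has obstruction bundle $(\ft/\ft_\tau)\otimes\E^*$, on which $\iota$ induces the identity. Thus, $\zeta$ restricts to $[O_\tau]\times\zeta_\tau$, where $\zeta_\tau$ is the analogous class for $\X_\tau$. The intersection of $\zeta_\tau$ with the zero section of $\ft_\tau\otimes\E^*$ is $[Q(\X_\tau,\be)]^\vir$. By \eqref{exp_e}, the pushforward of $\ga\cap[Q(\X_\tau,\be)]^\vir$ to $\A_\tau\times\Mb$ is the $T_\tau$-equivariant class
$$\sum_{\si\supset\tau}(a_\si\la+m_\si)(-\la)^{\dim\si-\dim\tau}\cap[\A_{\tau,\si}\times\Mb],$$
where $\A_{\tau,\si}\subset\A_\tau$ is the orbit closure corresponding to $\si$. Since $\la^2=0$, only $\si=\tau$ and $\si\gtrdot\tau$ contribute. In the first case, $\A_{\tau,\si}$ is a point. In the second, it is an affine line with weight $w_{\si\tau}$, and its localized integral is $1/w_{\si\tau}$. Integrating this class and its product with $\la$, we obtain \eqref{slice_e}.

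It remains to verify \eqref{global_e}. We twist all spaces by $\E$ and keep the same notation. By \eqref{comp_e}, the cosection $\kappa\iota$ of $F$ is
$$\xi\otimes\eta\longmapsto\lr{\eta,(\xi W)(u)}.$$
In particular, it is pulled back from $(\A\times\Mb)^\E$. The function $W$ is a general combination of the monomials of degree one, and these span the cone $K$. By Bertini's theorem, the functions $\xi W$, with $\xi\in\ft$, have no common zero on $O_\si$ if $\si\ne0$. The zero locus $Z$ of $\kappa\iota$ thus lies over the vertex of $\A$ and is proper. We claim that the localized Gysin maps of \cite{KiL} satisfy
\begin{equation}\label{gysin_e}
0^!_\kappa[\mathbf C]=0^!_{\kappa\iota}\,\iota^![\mathbf C]\qquad\hbox{in }A_*(Z).
\end{equation}

This holds for any cycle $\mathbf C$ in the kernel of $\kappa$. Both sides commute with proper pushforward, so we can assume that $\mathbf C$ is integral and dominates an integral base. If the base lies in $Z$, both sides are $0^![\mathbf C]$. Otherwise, after a blowup, the images of $\kappa$ and $\kappa\iota$ are $\O(-D)$ and $\O(-D')$ for Cartier divisors $D\le D'$. The kernels $E'$ and $F'$ of these two surjections are vector bundles. The class $[\mathbf C]\in A_*(E')$ is the pullback of a class $a$ on the base. By definition, the left-hand side of \eqref{gysin_e} is $-D\cdot a$. Since $\iota^{-1}(E')$ is the divisor $F'+F|_{D'-D}$ in $F$, the right-hand side is
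$$-D'\cdot a+(D'-D)\cdot a=-D\cdot a.$$

By \eqref{pfield_e} and \eqref{gysin_e}, the invariant of $Y$ is $(-1)^{c_1(V)\cdot\be}$ times the degree of $0^!_{\kappa\iota}$ applied to the twist of \eqref{exp_e}. Over $\ov O_\si$, the cosection $\kappa\iota$ descends to the bundle $(\ft/\ft_\si)\otimes\E^*$, of rank $\dim\si$. Its components form a system of parameters of degree one in the graded Cohen-Macaulay ring $\C[\si\cap M]$. They cut out a scheme of length $\Vol(\si)$. The class $0^!_{\kappa\iota}[\Lambda_\si]$ is the localized Euler class of this bundle, and so
$$0^!_{\kappa\iota}[\Lambda_\si]=(-1)^{\dim\si}\Vol(\si)\,[\Mb]=\ep_\si[\Mb].$$
By \eqref{twist_e}, the coefficient of $[\Lambda_\si]$ in the twist of \eqref{exp_e} is $(a_\si+m_\si(R))\la$. This gives \eqref{global_e} and completes the proof.

\subsection{Proof of Lemma~\ref{trace_lmm}}\label{trace_subs}

Let $\mathcal G$ be the equivariant genus-one Gromov-Witten potential of $\cZ$, evaluated along the mirror map. For toric Calabi-Yau manifolds, the equivariant analogue of \eqref{wall_e} is the main theorem of \cite{CK}, and $I_0=1$. Thus, $d\mathcal G\equiv d\sum y^\be\lr1_\be$.

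We use Givental's formula in the following form. Let $\Psi(1+z\mathsf R+\ldots)e^{U/z}$ be an asymptotic fundamental solution of $z\,dS=\mathsf AS$, indexed by the fixed points. Normalize it by
\begin{equation}\label{norm_e}
\mathsf R_{\al\al}\big|_{y=0}=-\frac1{12}\sum_j\frac1{\chi_{\al j}},
\end{equation}
where $\chi_{\al j}$ are the tangent weights at the fixed point $\al$. Then,
\begin{equation}\label{giv_e}
d\mathcal G=-\frac1{24}\sum_\al d\log\Psi_{1\al}+\frac12\tr(\mathsf R\,dU).
\end{equation}
This is proved by localization in \cite{Gi2}; see \cite{Zo} for general noncompact toric targets.

By \eqref{gauge_e} and \eqref{Phi_e}, $B^{-1}\Phi e^{U/z}$ is an asymptotic fundamental solution, and it is independent of the basis of $\cM$. At $y=0$, the integral defining $\mathcal I_\al$ becomes the product of the integrals $\int e^{(w-\chi_{\al j}\log w)/z}dw/w$. Using the basis $\phi_a(z\theta)$ and Stirling's formula, we see that this solution satisfies \eqref{norm_e}. Thus,
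$$\Psi=B_0^{-1}\Phi_0,\qquad\Psi_{1\al}=h_\al^{-1/2},\qquad
\mathsf R=\Phi_0^{-1}\Phi_1-\Psi^{-1}\mathsf C\Psi,\quad\hbox{where}\quad\mathsf C=B_0^{-1}B_1.$$
Since $\mathsf A=\Psi\,dU\,\Psi^{-1}$, \eqref{giv_e} becomes
\begin{equation}\label{giv_e2}
d\mathcal G=\frac1{48}\sum_\al d\log h_\al+\frac12\tr(\Phi_0^{-1}\Phi_1\,dU)-\frac12\tr(\mathsf C\mathsf A).
\end{equation}

The last trace is a polynomial in $t$ of degree zero, so we can compute it at $t=0$. By homogeneity, there $[\mu,B_0]=0$ and $[\mu,\mathsf C]=\mathsf C$. The coefficients of $z^0$ and $z^1$ in \eqref{gauge_e} give
$$B_0^{-1}dB_0+[\mathsf C,\mathsf A]=B_0^{-1}\Om_1B_0.$$
We multiply by $\mu$ and take the trace. Since $\tr(\mu[\mathsf C,\mathsf A])=\tr([\mu,\mathsf C]\mathsf A)$, we find that
$$\tr(\mathsf C\mathsf A)=\tr(\mu\Om_1)-\sum_kk\,d\log b_k.$$
Along with \eqref{giv_e2}, this is the first identity of the lemma.

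The same argument applies to $\cZ\times\C$, with a new weight $w$ on the second factor. On the left-hand side, $\lr1_\be$ is replaced by $\lr{1-\la/w}_\be$. On the right-hand side, $\Phi$ is multiplied by $w^{-1/2}(1-z/12w+\ldots)$, while $\Om$ and $b_k$ are unchanged. Comparing the coefficients of $1/w$ gives the second identity.

\subsection{Proof of Proposition~\ref{log_prp}}\label{log_subs}

Fix $t$ such that, for general $y$, \eqref{crit_e} has $N$ distinct solutions, with all $w_\nu\ne0$. By homogeneity, we can assume that all $t_\nu$ are integers. By \eqref{du_e}, the claim holds for $\om^\la$ and for the first term of $\om$. It remains to consider
$$\om_0=\tr(\Phi_0^{-1}\Phi_1\,dU)-\tr(\mu\Om_1).$$
It is enough to show that the restriction of $\om_0$ to a general rational line has simple poles. We pass to a finite cover $\Gamma$ of such a line, smooth and defined over a number field, on which all $x_\al$ and $h_\al^{1/2}$ are rational. A pole of order greater than one remains such on a cover. The forms $du_\al$ are distinct on $\Gamma$.

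Fix a point $\mathfrak p\in\Gamma(\ov\Q)$. Choose a basis $\upsilon_1,\upsilon_2,\ldots$ of the $\ov\Q$-span of the $du_\al$ whose orders at $\mathfrak p$ are distinct. By \eqref{du_e}, these orders are at least $-1$. We reduce modulo a prime above a large $p$. We require that all the above data, including $\Phi_0^{\pm1},\Phi_1,\Phi_2$ and the \'etale scheme \eqref{crit_e}, have good reduction, that the $du_\al$ remain distinct, and that the orders of $\om_0$ and of the $\upsilon_j$ at $\mathfrak p$ be preserved. Let $\F$ be the function field of the reduction of $\Gamma$ over $\ov\F_p$. We call a form \emph{logarithmic} if it equals $d\log f$ for some $f\in\F^*$. Such forms make up an $\F_p$-vector space, which contains the $du_\al$.

\begin{lmm}\label{modp_lmm}
There are $c_\al\in\F^p$ such that $\om_0+\sum_\al c_\al du_\al$ is logarithmic.
\end{lmm}

We first deduce the proposition. Write $\sum c_\al du_\al=\sum c_j'\upsilon_j$, with $c_j'\in\F^p$. For large $p$, the nonzero terms of this sum have distinct orders at $\mathfrak p$ modulo $p$, and so their leading terms cannot cancel. If some $c_j'$ had a pole at $\mathfrak p$, the order of the sum would be at most $-p+\max_j\operatorname{ord}_{\mathfrak p}\upsilon_j$. By Lemma~\ref{modp_lmm}, this order is at least $\min(-1,\operatorname{ord}_{\mathfrak p}\om_0)$, which is independent of $p$. Thus, for large $p$, all $c_j'$ are regular at $\mathfrak p$. By Lemma~\ref{modp_lmm} again, $\operatorname{ord}_{\mathfrak p}\om_0\ge-1$, as needed.

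We now prove Lemma~\ref{modp_lmm}. Put $\rho=1/z$. Let $\V$ be the free $\F[\rho]$-module with basis $\rho^{\mu_a}e_a$, and with the connection
$$\nabla e=\rho\,\Om(1/\rho)\,e.$$
By homogeneity, $\nabla$ preserves $\V$. Before restricting to $\Gamma$, we form the $p$-curvatures
$$\psi_i=\nabla_{\theta_i}^p-\nabla_{\theta_i}.$$
They restrict to commuting horizontal endomorphisms of $\V$. Let $\hat w_\nu=\rho t_\nu+\sum_id^{(i)}_\nu\theta_i$. In characteristic $p$,
$$\prod_{c=0}^{p-1}(\hat w_\nu-c)=\hat w_\nu^p-\hat w_\nu=(\rho^p-\rho)t_\nu+\sum_id_\nu^{(i)}\psi_i.$$
These operators are central, and $e_1$ generates the system. The relations $\square_{pd}\,e_1=0$ thus say that the endomorphisms $\psi_i/(\rho^p-\rho)$ satisfy \eqref{crit_e}, with $y$ replaced by $y^p$. These equations define a reduced scheme with points $x_\al^p$. We obtain orthogonal idempotents $\pi_\al$ with sum $1$, which are polynomials in the $\psi_i/(\rho^p-\rho)$ with coefficients in $\F^p$.

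The $\pi_\al$ are horizontal and preserve $\V$ away from $\rho\in\F_p$. In the basis $e$, the operators $\psi_i/(\rho^p-\rho)$ are regular at $z=0$, with values $\Om_0(\theta_i)^p$. Thus, each $\pi_\al$ is regular at $z=0$ and has rank one. Let
$$\cL=\bigoplus_\al\pi_\al\V\supset\V.$$
The quotient $\cL/\V$ is annihilated by a power of $\rho^p-\rho$. Write a generator of the free module $\pi_\al\V$ as $\rho^{k_\al}f_\al$, where $k_\al\in\Z$ and $f_\al$ is regular and nonzero at $z=0$ in the basis $e$. The connection form of this generator is a polynomial in $\rho$, which equals $\rho\,du_\al+O(1)$ as $\rho\to\infty$. Therefore,
$$\nabla f_\al=(\rho\,du_\al+\eta_\al)f_\al,$$
where $\eta_\al$ does not depend on $\rho$.

Write $e=\tilde\Phi(z)f$, and put $\eta=\operatorname{diag}(\eta_\al)$. The matrix $P=\Phi^{-1}\tilde\Phi$ is defined modulo $z^3$. By \eqref{Phi_e},
$$z\,(dP+P\eta)=[dU,P]\mod z^3.$$
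Since the $du_\al$ are distinct, the off-diagonal entries of this equation show that $P_0$ and $P_1$ are diagonal. The diagonal entries then give $dP_i+P_i\eta=0$ for $i=0,1$. Thus, each $\eta_\al$ is logarithmic, and the entries $c_\al$ of $P_0^{-1}P_1$ satisfy $dc_\al=0$, i.e.~$c_\al\in\F^p$. Furthermore,
\begin{equation}\label{tilde_e}
\tr(\tilde\Phi_0^{-1}\tilde\Phi_1\,dU)=\tr(\Phi_0^{-1}\Phi_1\,dU)+\sum_\al c_\al du_\al.
\end{equation}

We finish by comparing traces. Let $\V_\ell\subset\V$ and $\cL_\ell\subset\cL$ consist of the elements with a pole of order at most $\ell$ at $z=0$, relative to the basis $e$. These $\F$-vector spaces have bases
$$\{\rho^je_a:\mu_a\le j\le\ell\}\qquad\hbox{and}\qquad\{\rho^jf_\al:k_\al\le j\le\ell\}.$$
Take $\ell$ such that $p$ divides $\ell+1$, and so large that $\cL_\ell/\V_\ell=\cL/\V$. The span $\mathcal S$ of the $\rho^{\ell+1}e_a$ is a complement to $\V_\ell$ in $\V_{\ell+1}$, and to $\cL_\ell$ in $\cL_{\ell+1}$. Composing $\nabla$ with the projection along $\mathcal S$, we obtain a connection on $\cL_\ell$. It preserves $\V_\ell$ and induces $\nabla$ on $\cL/\V$. Modulo logarithmic forms, the trace of a connection matrix is independent of the basis and is additive in exact sequences.

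The trace on $\V_\ell$ is
$$\sum_a(\ell+1-\mu_a)(\Om_1)_{aa}=-\tr(\mu\Om_1).$$
The module $\cL/\V$ is a quotient of $\cL/(\rho^p-\rho)^i\cL$ for some $i$. Its composition factors thus have rank one, with connection forms $j\,du_\al+\eta_\al$ for $j\in\F_p$. The trace on $\cL/\V$ is therefore logarithmic. Finally, $e=\tilde\Phi f$ implies that
$$\rho^{\ell+1}f=-\rho^\ell\,\tilde\Phi_0^{-1}\tilde\Phi_1f\qquad\hbox{modulo}\quad\mathcal S+\cL_{\ell-1}.$$
Thus, the trace on $\cL_\ell$ is
$$\sum_\al(\ell+1-k_\al)\eta_\al-\tr(\tilde\Phi_0^{-1}\tilde\Phi_1\,dU).$$
We conclude that $\tr(\tilde\Phi_0^{-1}\tilde\Phi_1\,dU)-\tr(\mu\Om_1)$ is logarithmic. By \eqref{tilde_e}, this is the statement of Lemma~\ref{modp_lmm}. The proof of Proposition~\ref{log_prp} is complete.

\end{document}
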